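\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\LL}[2]{L^{#1}_tL^{#2}_x}
\newcommand{\tu}{\tilde u}
\newcommand{\tP}{\tilde P}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the uniqueness of Schr\"odinger maps in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the microlocal gauge renormalization of Tao and of Klainerman and
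Rodnianski to weak solutions of the Schr\"odinger map equation from $\R^{1+2}$
to $S^2$. We show that every initial map of finite energy, with no restriction on
size, degree or symmetry, has exactly one global weak solution with
nonincreasing energy. Away from finitely many times this solution is continuous
in the energy norm and conserves energy. In particular the equation is locally
well-posed in the critical energy space for large data, and uniqueness holds
without any auxiliary space-time norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $u:I\times\R^2\to S^2\subset\R^3$, where $I$ is a time interval. The map $u$
is a Schr\"odinger map if
\begin{equation}\label{sm}
\pr_tu=u\times\Delta u=\pr_a(u\times\pr_au).
\end{equation}
The index $a$ is summed over $1,2$. Greek indices take the values $0,1,2$, with
$\pr_0=\pr_t$. The equation is invariant under the time reversal
$u\mapsto-u(-t,x)$ and the scaling $u\mapsto u(\lambda^2t,\lambda x)$. Both
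preserve the formally conserved energy
\[
E(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx .
\]
Let $\EE$ be the set of maps $\R^2\to S^2$ with gradient in $L^2$. A sequence
converges in $\EE$ if it converges in $L^2_{loc}$ and its gradients converge in
$L^2$.

\begin{definition}
A weak solution on $I$ is a map $u:I\to\EE$ which is continuous into
$L^2_{loc}$, has bounded energy on compact subintervals, and satisfies the
divergence form of \eqref{sm} in the sense of distributions.
\end{definition}

The equation gives $\pr_tu\in L^\infty_tH^{-1}_x$. Hence any distributional
solution with $|u|=1$ and $\nabla u\in\LL\infty2$ becomes a weak solution after a
change on a null set of times. For a weak solution, $\nabla u$ is weakly
continuous in $L^2$. The energy is therefore lower semicontinuous in time, and
\begin{equation}\label{jump}
\limsup_{t\downarrow s}\|\nabla u(t)-\nabla u(s)\|_{L^2}^2
=2\limsup_{t\downarrow s}\big(E(u(t))-E(u(s))\big).
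\end{equation}

We shall use the following algebraic structure of \eqref{sm}.

\begin{proposition}\label{alg}
Let $u\in\EE$, let $w\in S^2$ be a constant vector, and set $z=u-w$ and
$\Pi=I-ww^t$. Then
\begin{align}
w\cdot z&=-\tfrac12|z|^2,\qquad
w\cdot(u\times\pr_au)=w\cdot(z\times\pr_az),\label{alg1}\\
w\times(u\times\pr_au)&=-\Pi\pr_au+\tfrac12|z|^2\pr_az-(z\cdot\pr_az)z.\label{alg2}
\end{align}
\end{proposition}

\begin{proof}
The identities \eqref{alg1} follow from $|w+z|=1$ and $\pr_au=\pr_az$. The left
side of \eqref{alg2} equals $(w\cdot\pr_au)(w+z)-(w\cdot u)\pr_au$. Now use
$w\cdot u=1-\frac12|z|^2$ and $w\cdot\pr_au=-z\cdot\pr_az$.
\end{proof}

\begin{remark}
If $w$ depends on $(t,x)$, the covariant derivative $D_\alpha=\Pi\pr_\alpha$ of
vector fields orthogonal to $w$ is
\begin{equation}\label{conn}
D_\alpha=\pr_\alpha+A_\alpha,\qquad A_\alpha=w\,\pr_\alpha w^t-\pr_\alpha w\,w^t .
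\end{equation}
The matrices $A_\alpha$ are antisymmetric, and their curvature is quadratic in
$\pr w$. Klainerman and Rodnianski \cite{KR} showed that these two properties
are what makes Tao's renormalization \cite{T} work for wave maps. They allow one
to remove the connection, up to quadratic terms, by a rotation built one
frequency at a time. We use them in the same way.
\end{remark}

Our main result is the following.

\begin{main}
For every $E_0>0$ there is $\eta>0$ such that the following hold for each
$u_0\in\EE$ with $E(u_0)\le E_0$.

i) There is exactly one weak solution $u$ on $[0,\infty)$ with $u(0)=u_0$ whose
energy is nonincreasing.

ii) There are times $0=T_0<T_1<\dots<T_N<T_{N+1}=\infty$, $N\ge0$, such that on
each $[T_r,T_{r+1})$ the solution is continuous into $\EE$ and has constant
energy. On compact subintervals of these intervals, $\nabla u\in L^4_{t,x}$. At
each of $T_1,\dots,T_N$ the energy drops by at least $\eta$.

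iii) Let $\tu$ be any weak solution on $[0,T)$ with $\tu(0)=u_0$. If
\begin{equation}\label{small-jump}
\limsup_{t\downarrow s}E(\tu(t))\le E(\tu(s))+\eta
\end{equation}
for every $s\in[0,T)$, then $\tu=u$. If instead $E(\tu(t))\le E(u_0)$ for all
$t$, then $\tu=u$ on $[0,\min(T,T_1))$.

iv) If $u_0^n\to u_0$ in $\EE$, the solutions given by i) converge to $u$ in
$\EE$, uniformly on compact subintervals of $[0,T_1)$.
\end{main}

Condition \eqref{small-jump} holds for every solution in $C([0,T);\EE)$. It also
holds for every weak solution whose energy stays below $\eta$.

\begin{remark}
Global weak solutions were constructed by Sulem, Sulem and Bardos \cite{SSB}.
The earlier uniqueness theorems for general data need more regularity than the
energy provides; see \cite{McG}, and \cite{KK}, where $\nabla u\in H^s$ with
$s>3/4$. The closest earlier result is that of Bejenaru, Ionescu, Kenig and
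Tataru \cite{BIKT}. For small energy they prove global regularity and extend the
flow of smooth solutions continuously to the energy space. Their theorem does not
apply to an arbitrary weak solution. For large energy there are results under
equivariance, such as \cite{GKT}, and conditional regularity criteria
\cite{Sm,DS,CH}. To our knowledge, uniqueness of finite energy weak solutions was
open even for small energy, and local well-posedness in $\EE$ was open for large
data without symmetry.

The Main Theorem is the counterpart of the theorems of Struwe and Freire
\cite{St,Fr} for the harmonic map heat flow. For unconditional uniqueness in
other critical dispersive problems see \cite{MP,CHS}.
\end{remark}

\begin{remark}
Some condition on the energy is necessary. The solutions of \cite{MRR,Pe}
concentrate energy at a finite time $T$, so their weak limit at $T$ has strictly
smaller energy. Reversing time gives a weak solution whose energy jumps up at the
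initial time, and it differs from the solution in i). We do not determine the
best value of $\eta$, nor the least energy at which $N>0$ can occur.
\end{remark}

The Main Theorem will be deduced from a local statement.

\begin{theorem}\label{local}
For every $E_0>0$ there is $\eta>0$ with the following property. Let $u,\tu$ be
weak solutions on $[0,T]$ with $u(0)=\tu(0)$ and $E(u(0))\le E_0$. If both satisfy
\eqref{small-jump} at $s=0$, then $u=\tu$ on $[0,\tau]$ for some $\tau>0$.
\end{theorem}

\section{Notation, linear estimates and main proposition}

Fix a smooth radial function equal to $1$ for $|\xi|\le1$ and supported in
$|\xi|\le2$. For real $s$, let $P_{\le s}$ be the Fourier multiplier in $x$ given
by this function of $2^{-s}\xi$. For integer $j$ set
$P_j=P_{\le j}-P_{\le j-1}$. We write
\[
u_{\le s}=P_{\le s}u,\qquad u_{>s}=u-u_{\le s},\qquad u_j=P_ju,\qquad
\phi_j=2^ju_j .
\]
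Let $\omega_j(x)=4^j(1+2^j|x|)^{-10}$. For a function $v$ of frequency $2^j$ we
put $v^*=\omega_j*|v|$, so that $|v|+2^{-j}|\nabla v|\les v^*$.

Let $\tP_l$ be a smooth multiplier equal to $1$ on the support of $P_l$ and
supported in $2^{l-2}\le|\xi|\le2^{l+2}$. We split $\tP_l=\sum_eQ_e$, where
$e\in\{\pm e_1,\pm e_2\}$. Each $Q_e$ has a real smooth symbol, a fixed function
of $2^{-l}\xi$, supported in the part of that annulus where
$\xi\cdot e\ge2^{l-3}$.

Besides the Bernstein and Littlewood-Paley inequalities we quote only the
following linear facts. The first is the Strichartz estimate. The second follows
from it and the embedding $V^2\subset U^3$; see \cite{KT} and
\cite[Section 2]{HHK}.

\begin{theorem}\label{strich}
Let $W:[t_0,t_1]\to L^2(\R^2)$ be continuous, with $W(t_1)=0$. Then
\[
\|W\|_{\LL\infty2}+\|W\|_{\LL36}\les A
\]
in each of the following cases.

a) $\|(\pr_t-i\Delta)W\|_{\LL{3/2}{6/5}}\le A$.

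b) $\sum_r\|e^{-is_{r+1}\Delta}W(s_{r+1})-e^{-is_r\Delta}W(s_r)\|_{L^2}^2\le A^2$
for every finite increasing sequence $(s_r)$ in $[t_0,t_1]$.
\end{theorem}

Rescaling will reduce Theorem \ref{local} to weak solutions on $[0,1]$ which
satisfy, at every time,
\begin{equation}\label{H}
\|\nabla u\|_{L^2}\le\Lambda,\qquad
\sum_{j\ge1}\|\phi_j\|_{L^2}^2\le\eps^2,\qquad
\|\phi_j\|_{L^2}\le2^{-j/6}\eps\quad(j\le0).
\end{equation}
From now on implicit constants may depend on $\Lambda$, and $\eps$ is small
depending on $\Lambda$. Let $S(I)=\LL63\cap\LL36$ on $I\times\R^2$, with the sum
of the two norms. For integers $n\ge0$ define
\[
M_n=\eps+\sup\Big\{\Big(\sum_{j\le k}\|\phi_j\|_{S(I)}^2\Big)^{1/2}:\
k\ge1,\ I\subset[0,1],\ |I|\le4^{n-k}\Big\}.
\]
If $4^j|I|\le1$, Bernstein's inequality gives
$\|\phi_j\|_{S(I)}\les(4^j|I|)^{1/6}\|\phi_j\|_{\LL\infty2}$. Hence
\begin{equation}\label{base}
\|\phi_j\|_{S([0,1])}\les2^{j/6}\eps\quad(j\le0),\qquad M_0\les\eps .
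\end{equation}
Cutting an interval into four shows that $M_{n+1}\le4M_n$. In particular every
$M_n$ is finite, although $u$ is only a weak solution.

\begin{proposition}[Main Proposition]\label{mainprop}
There is $C_1=C_1(\Lambda)$ such that, if $u$ is a weak solution satisfying
\eqref{H} with $\eps$ small, and $M_n\le1$, then
\[
M_n\le C_1(\eps+M_n^2).
\]
\end{proposition}

We may assume that $C_1\ge1$, $M_0\le2C_1\eps$ and $64C_1^2\eps\le1$. If
$M_n\le2C_1\eps$, then $M_{n+1}\le8C_1\eps$, and the proposition improves this to
$M_{n+1}\le2C_1\eps$. By induction, and then by taking $n=k$ and $I=[0,1]$,
\begin{equation}\label{allM}
\sup_nM_n\les\eps,\qquad \sum_j\|\phi_j\|_{S([0,1])}^2\les\eps^2 .
\end{equation}

Until the end of Section 5 we fix $n$, $k\ge1$ and $I=[t_0,t_1]\subset[0,1]$ with
$|I|\le4^{n-k}$. We write $M=M_n\le1$, and take all space-time norms over
$I\times\R^2$. Let us list the bounds contained in the definition of $M$.

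For $j>k$, cut $I$ into $4^{j-k}$ equal intervals. This gives
\begin{equation}\label{growth}
\|\phi_j\|_{\LL63}\le2^{(j-k)/3}M,\qquad \|\phi_j\|_{\LL36}\le2^{2(j-k)/3}M .
\end{equation}
All the exponents lie in $[2,\infty)$, so the Littlewood-Paley and Minkowski
inequalities give
\begin{equation}\label{lowx}
\|\nabla u_{\le s}\|_S\les M\qquad(s\le k+10).
\end{equation}
We also have
\begin{equation}\label{lowt}
\|\pr_tu_{\le s}\|_{\LL63}\les2^sM\qquad(s\le k).
\end{equation}
To see this write $\pr_tu_{\le s}=\pr_aP_{\le s}(u\times\pr_au)$. The part
containing $\pr_au_{\le\lceil s\rceil+5}$ is bounded by \eqref{lowx}, since
$|u|=1$. In the part containing $\pr_au_j$, $j>\lceil s\rceil+5$, only the
frequencies of $u$ comparable to $2^j$ contribute. They have $\LL\infty2$ norm
$O(2^{-j})$. Bernstein's inequality from $L^{6/5}$ to $L^3$ bounds this part by
$2^s2^{s-j}\|\phi_j\|_{\LL63}$, which is summable by \eqref{growth}.

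For $1\le l\le k$ define
\[
b_l=\sum_{j>l-10}\Big(2^{(l-j)/2}\|\phi_j\|_{\LL63}+2^{l-j}\|\phi_j\|_{\LL36}\Big),
\qquad c_l=\|\phi_l(t_0)\|_{L^2}+Mb_l .
\]
By \eqref{growth}, the terms with $j>k$ contribute $O(2^{(l-k)/2}M)$ to $b_l$.
Applying Young's inequality to the other terms, we obtain
\begin{equation}\label{env}
\sum_{l=1}^kb_l^2\les M^2,\qquad \sum_{l=1}^kc_l^2\les\eps^2+M^4 .
\end{equation}
In view of \eqref{base} and \eqref{env}, the Main Proposition follows from
\begin{equation}\label{goal}
\|\phi_l\|_S\les c_l,\qquad1\le l\le k .
\end{equation}

There are two obstacles to \eqref{goal}. First, the frequencies above $2^k$ are
controlled only on shorter intervals, which causes the losses in \eqref{growth}.
In Section 3 we show that their effect on $\phi_l$ decays fast enough to pay for
these losses. What remains is a linear Schr\"odinger equation with the connection
\eqref{conn}. Second, the connection is not a perturbation, and for large energy
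it is not small even after a change of gauge. In Section 4 we obtain energy and
bilinear estimates from conservation laws which need no gauge. In Section 5 we
renormalize and bound the remaining magnetic term by those estimates, so that its
size does not matter. Section 6 proves Theorem \ref{local}, and Section 7 the
Main Theorem.

Several of the tools are borrowed. Strichartz estimates on frequency dependent
intervals appear in \cite{BGT,KTz}. Section 4 uses the interaction identities of
Planchon and Vega \cite{PV}, which were applied to Schr\"odinger maps in
\cite{Sm,DS} and to quasilinear flows in \cite{IT}. The gauge is the continuous
version, due to Sterbenz and Tataru \cite{ST}, of the construction in
\cite{T,KR}. Section 6 ends with the argument of Yudovich \cite{Y}, applied to an
$L^2$ difference estimate of the kind used in \cite{McG}.

\section{Reduction to a covariant linear equation}

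Fix $1\le l\le k$. By \eqref{H} we have
$\|\nabla u_{\le l}\|_{L^\infty}\les2^l\eps$ and $\|u_{>l}\|_{L^2}\les2^{-l}\eps$.
Thus the average of $|u-u_{\le l}(x)|$ over the disc $B(x,2^{-l})$ is $O(\eps)$,
and so $|u_{\le l}|\ge\frac12$. Set
\[
w=u_{\le l}/|u_{\le l}|,\qquad \Pi=I-ww^t .
\]
Since $w$ is the point of the sphere nearest to $u_{\le l}$, we have
$|w-u_{\le l}|\le|u_{>l}|$. By \eqref{lowx} and \eqref{lowt},
\begin{equation}\label{dw}
\|\nabla w\|_{\LL63}+2^{-l}\|\pr_tw\|_{\LL63}\les M .
\end{equation}
Dot and cross products are extended bilinearly to complex vectors.

\begin{proposition}\label{cov}
The fields
\[
\chi=\Pi\phi_l-iw\times\phi_l,\qquad \chi_a=\Pi\pr_a\phi_l-iw\times\pr_a\phi_l
\]
satisfy
\begin{equation}\label{system}
D_0\chi=iD_a\chi_a+F,\qquad D_a\chi=\chi_a+F_a,
\end{equation}
where $\|F\|_{\LL{3/2}{6/5}}+2^l\|F_a\|_{\LL{3/2}{6/5}}\les M^2b_l$.
\end{proposition}

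This is a consequence of the next lemma, which we shall use again in Section 4.

\begin{lemma}\label{multi}
Let $y=q(-i2^{-l}\nabla)\phi_l$, where $q$ is a fixed smooth symbol, and define
$f$ by
\begin{equation}\label{eqy}
w\times\pr_ty=-\Pi\Delta y+f .
\end{equation}
Then $\|y\|_S\les b_l$ and
\begin{align}
\|w\cdot y\|_{\LL3{3/2}}+\|w\cdot y\|_{\LL22}+\|w\cdot y\|_{\LL{3/2}3}
&\les2^{-l}Mb_l,\label{n1}\\
\|w\cdot\pr_ty\|_{\LL3{3/2}}&\les2^lMb_l,\label{n2}\\
\|f\|_{\LL{3/2}{6/5}}&\les M^2b_l .\label{n3}
\end{align}
\end{lemma}

\begin{proof}
The bound for $y$ is immediate. Write $y=2^lK*u$, where $K(x)=4^lK_0(2^lx)$ and
$K_0$ is a Schwartz function with Fourier support in $\frac12\le|\xi|\le2$. For a
fixed point $(t,x)$ apply Proposition \ref{alg} to $z=u(t,\cdot)-w(t,x)$. Since
$\int K=0$, at this point
\begin{align*}
w\cdot y&=-2^{l-1}K*|z|^2,\\
w\cdot\pr_ty&=2^l\pr_aK*\big(w\cdot(z\times\pr_az)\big),\\
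f&=2^l\pr_aK*\big(\tfrac12|z|^2\pr_az-(z\cdot\pr_az)z\big).
\end{align*}
Decompose $z=\sum_{j\ge l-10}z_j$, with $z_j=u_j$ for $j>l-10$ and
$z_{l-10}=u_{\le l-10}-w(t,x)$. The partial sums converge boundedly almost
everywhere and their gradients converge in $L^2$, so we may expand the products.
A term of the expansion vanishes unless its largest index is greater than $l-10$
and exceeds the second largest by at most $20$.

Let $Z$ be $\LL63$ or $\LL36$. Put $\nu_j(Z)=\|\phi_j\|_Z$ for $j>l-10$, and
$\nu_{l-10}(Z)=M$. In the convolutions, $z_j$ and $\nabla z_j$ are evaluated at
$x-h$. For fixed $h$ these values, as functions of $(t,x)$, satisfy
\[
\|z_j\|_Z+2^{-j}\|\nabla z_j\|_Z\les(1+2^l|h|)\,2^{-j}\nu_j(Z).
\]
For $j=l-10$ this follows from \eqref{lowx}, from $b_l\les M$, and from
\[
|z_{l-10}(x-h)|\le|u_{\le l-10}(x-h)-u_{\le l-10}(x)|+\sum_{j>l-10}|u_j(x)| .
\]
The powers of $1+2^l|h|$ are absorbed by the decay of $K$.

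Consider a cubic term with indices $j_1\le j_2\le j_3$. Wherever the derivative
falls, it costs at most $2^{j_3}\les2^{(j_2+j_3)/2}$. By H\"older's inequality the
term contributes to \eqref{n3} at most a constant times
\[
2^{l-j_1}\nu_{j_1}(\LL36)\cdot2^{(l-j_2)/2}\nu_{j_2}(\LL63)
\cdot2^{(l-j_3)/2}\nu_{j_3}(\LL63).
\]
Since $j_3>l-10$, the sum is $O((M+b_l)^2b_l)$. This proves \eqref{n3}.

In the same way, a term of $w\cdot\pr_ty$ with indices $j_1\le j_2$ is bounded in
$\LL3{3/2}$ by
\[
2^l\cdot2^{(l-j_1)/2}\nu_{j_1}(\LL63)\cdot2^{(l-j_2)/2}\nu_{j_2}(\LL63),
\]
which gives \eqref{n2}. A term of $w\cdot y$ is bounded by
$2^{-l}\cdot2^{l-j_1}\nu_{j_1}(Z)\cdot2^{l-j_2}\nu_{j_2}(Z)$, in $\LL3{3/2}$ if
$Z=\LL63$ and in $\LL{3/2}3$ if $Z=\LL36$. Summing and interpolating gives
\eqref{n1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cov}]
Take $y=\phi_l$. By \eqref{eqy},
\begin{equation}\label{eqy2}
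\Pi\pr_ty=w\times\Delta y-w\times f .
\end{equation}
For any vector function $v$ we have
$D_\alpha(\Pi v)=\Pi\pr_\alpha v-(w\cdot v)\pr_\alpha w$. Writing $J=w\times$, we
get
\begin{align*}
D_0(\Pi y)&=JD_a(\Pi\pr_ay)+(w\cdot\pr_ay)J\pr_aw-(w\cdot y)\pr_tw-Jf,\\
D_a(\Pi y)&=\Pi\pr_ay-(w\cdot y)\pr_aw .
\end{align*}
On fields orthogonal to $w$, the operator $J$ commutes with $D_\alpha$ and
$(1-iJ)J=i(1-iJ)$. Applying $1-iJ$ gives \eqref{system}. The errors are bounded by
\eqref{n3}, by \eqref{dw}, and by the $\LL22$ bound in \eqref{n1} for $y$ and
$2^{-l}\pr_ay$.
\end{proof}

\section{Fast waves cross slow waves}

In the next definition $\Theta$ and $y$ are Lipschitz functions of $t\in I$ with
values in $L^2(\R^2;\mathbb{C}^3)$.

\begin{definition}
We call $\Theta$ a \emph{slow wave} of frequency $2^j$ and size $A$ if its Fourier
support lies in $|\xi|\le2^{j+1}$ and
\[
\pr_t|\Theta|^2+\dv p=g,\qquad|p|\le2|\Theta||\nabla\Theta|,\qquad
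\|\Theta\|_{\LL\infty2}^2+\|g\|_{L^1_{t,x}}\le A^2 .
\]
We call $y$ a \emph{fast wave} of frequency $2^l$ and size $A$ if its Fourier
support lies in that of one of the $Q_e$, and there is a real function $\sigma$,
Lipschitz in $t$ with values in $L^1$, such that
\[
\pr_t\sigma+2\dv\im(\bar y\cdot\nabla y)=g,\qquad|\sigma|\le|y|^2,\qquad
\|y\|_{\LL\infty2}^2+\|g\|_{L^1_{t,x}}\le A^2 .
\]
\end{definition}

Both notions are invariant under translations in $x$.

\begin{lemma}\label{bil}
There is an absolute constant $C_0$ such that, if $\Theta$ is a slow wave of
frequency $2^j$ and size $A$, $y$ is a fast wave of frequency $2^l$ and size $A'$,
and $j\le l-C_0$, then
\[
\big\||\Theta||y|\big\|_{L^2_{t,x}}\les2^{(j-l)/2}AA' .
\]
\end{lemma}

\begin{proof}
We may take $e=e_1$. Let $\kappa_0$ be the convolution of $(1+r^2)^{-1}$ with a
nonzero nonnegative Schwartz function on $\R$ whose Fourier support lies in
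$[-1,1]$. Then $\kappa_0$ is positive and square integrable, and
$|\kappa_0'|\les\kappa_0$. Put $\kappa=\kappa_0(2^j(x_1-x_1'))$ and
$\zeta(r)=\int_{-\infty}^{2^jr}\kappa_0^2$. Define
\begin{align*}
H(t)&=\iint\zeta(x_1-x_1')\,\sigma(x)\,|\Theta(x')|^2\,dx\,dx',\\
Z(t)&=\iint\kappa^2\,|y(x)|^2\,|\Theta(x')|^2\,dx\,dx' .
\end{align*}
Then $|H|\les(AA')^2$. Up to an error whose $L^1_t$ norm is $O((AA')^2)$,
\[
H'=2^j\iint\kappa^2\Big(2\im(\bar y\cdot\pr_1y)(x)\,|\Theta(x')|^2
-\sigma(x)\,p_1(x')\Big)\,dx\,dx' .
\]
For fixed $x'$, the function $\kappa y$ has Fourier support in
$\xi_1\ge2^{l-4}$. Therefore
\[
\int\kappa^2\im(\bar y\cdot\pr_1y)\,dx
=\im\int\overline{\kappa y}\cdot\pr_1(\kappa y)\,dx
\ge2^{l-4}\int\kappa^2|y|^2\,dx .
\]
For fixed $x$, the function $\kappa\Theta$ has Fourier support in
$|\xi|\le2^{j+2}$. Bernstein's inequality and $|\kappa_0'|\les\kappa_0$ give
\[
\int\kappa^2|p|\,dx'\les2^j\int\kappa^2|\Theta|^2\,dx',\qquad
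|\Theta(x)|^2\les4^j\int\kappa^2|\Theta|^2\,dx' .
\]
If $C_0$ is large, the main term of $H'$ is thus at least $2^{j+l-4}Z$. Hence
\[
\big\||\Theta||y|\big\|_{L^2_{t,x}}^2\les4^j\int_IZ\,dt\les2^{j-l}(AA')^2.\qedhere
\]
\end{proof}

Set $m_j=c_j$ for $1\le j\le k$, and $m_j=\|\phi_j(t_0)\|_{L^2}+2^j$ for $j\le0$.
By \eqref{H} and \eqref{env}, $\sum_{j\le k}m_j^2\les1$.

\begin{proposition}\label{waves}
i) For $j\le k$, $\phi_j$ is a slow wave of frequency $2^j$ and size $O(m_j)$. In
particular $\|\phi_j\|_{\LL\infty2}\les m_j$.

ii) For $1\le l\le k$, each $Q_e\phi_l$ is a fast wave of frequency $2^l$ and size
$O(c_l)$.
\end{proposition}

\begin{proof}
For $j\le0$, equation \eqref{sm} gives $\|\pr_t\phi_j\|_{L^2}\les4^j$, and we take
$p=0$.

Now let $1\le l\le k$ and use the notation of Section 3. Three vectors orthogonal
to $w$ have zero triple product. As $\pr_\alpha w$ is orthogonal to $w$, it
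follows that
\begin{equation}\label{triple}
|v\cdot(\pr_\alpha w\times v')|\les
|\pr_\alpha w|\,\big(|w\cdot v||v'|+|v||w\cdot v'|\big).
\end{equation}

For $y=\phi_l$, \eqref{eqy2} gives $\pr_t|y|^2+\dv p=g$ with
$p_a=-2y\cdot(w\times\pr_ay)$ and
\[
\tfrac12g=-y\cdot(\pr_aw\times\pr_ay)-y\cdot(w\times f)+(w\cdot y)(w\cdot\pr_ty).
\]
We estimate the first term by \eqref{triple}, placing $\nabla w$ in $\LL63$, the
component along $w$ in $\LL22$, and the remaining factor in $\LL36$. The second
term is estimated by \eqref{n3}, and the third by \eqref{n1} and \eqref{n2}. This
gives $\|g\|_{L^1_{t,x}}\les M^2b_l^2$. Integrating the identity, we also get
$\|\phi_l\|_{\LL\infty2}\les c_l$. This proves i).

For $y=Q_e\phi_l$ put $\sigma=\im(\bar y\cdot(w\times y))$, so that
$|\sigma|\le|y|^2$ and
\[
\pr_t\sigma=2\im\big(\bar y\cdot(w\times\pr_ty)\big)
+\im\big(\bar y\cdot(\pr_tw\times y)\big).
\]
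By \eqref{eqy}, $\pr_t\sigma+2\dv\im(\bar y\cdot\nabla y)=g$ with
\[
g=\im\Big(2(w\cdot\bar y)(w\cdot\Delta y)+2\bar y\cdot f
+\bar y\cdot(\pr_tw\times y)\Big).
\]
For the first term use the $\LL22$ bound in \eqref{n1} for $y$ and
$4^{-l}\Delta y$. For the second use \eqref{n3}. For the third use \eqref{triple},
\eqref{dw} and \eqref{n1}. Again $\|g\|_{L^1_{t,x}}\les M^2b_l^2$, and ii)
follows.
\end{proof}

We record the form in which these results will be used. For fixed $l$, let
$\tilde m_j=m_j$ if $j\le l-C_0$, and $\tilde m_j=1$ if $l-C_0<j\le l+2$. Then
$\sum\tilde m_j^2\les1$. If $y$ is a fast wave of frequency $2^l$ and size $A$,
\begin{equation}\label{bil2}
\|\phi_j^*\,y^*\|_{L^2_{t,x}}\les2^{(j-l)/2}\tilde m_j\big(A+M\|y\|_{\LL36}\big),
\qquad j\le l+2 .
\end{equation}
For $j\le l-C_0$ this is Lemma \ref{bil}, averaged over translations. For the
other $j$ it is H\"older's inequality. Since $Mb_l\le c_l$, we have in particular
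\begin{equation}\label{bil3}
\|\phi_j^*\,\phi_l^*\|_{L^2_{t,x}}\les2^{(j-l)/2}\tilde m_jc_l,\qquad j\le l+2 .
\end{equation}

\section{The renormalization}

We keep $1\le l\le k$ fixed, and rotate the connection $A_\alpha$ of $w$ into a
quadratic one.

\begin{proposition}\label{gauge}
There is a Lipschitz map $U:I\times\R^2\to SO(3)$ such that the matrices
$B_\alpha=U^t(\pr_\alpha U+A_\alpha U)$ satisfy
\begin{equation}\label{B}
|B_\alpha|\les|\pr_\alpha u_{\le-l}|
+\int_{-l}^l|\pr_su_{\le s}|\,|\pr_\alpha u_{\le s}|\,ds .
\end{equation}
Moreover $\|\nabla U\|_{\LL63}\les M$.
\end{proposition}

\begin{proof}
Let $\rho$ be a smooth function on $\R^3$ with $\rho(v)=|v|^{-2}$ for
$|v|\ge\frac12$. Let $v=u_{\le s}$, and for $\mu\in\{s,0,1,2\}$ define the
antisymmetric matrices
\[
\mathcal A_\mu=\rho(v)\big(v\,\pr_\mu v^t-\pr_\mu v\,v^t\big).
\]
At $s=l$ we have $\mathcal A_\alpha=A_\alpha$. The function $v$ is bounded, smooth
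in $(s,x)$, and Lipschitz in $t$ together with its $(s,x)$ derivatives. In the
curvature
\[
\mathcal F_\alpha=\pr_s\mathcal A_\alpha-\pr_\alpha\mathcal A_s
+[\mathcal A_s,\mathcal A_\alpha]
\]
the second derivatives of $v$ cancel, so that
$|\mathcal F_\alpha|\les|\pr_sv||\pr_\alpha v|$.

Solve $\pr_s\mathcal U+\mathcal A_s\mathcal U=0$ with $\mathcal U=I$ at $s=-l$. By
antisymmetry, $\mathcal U\in SO(3)$. Differentiation gives
\[
\pr_s\big(\mathcal U^t(\pr_\alpha\mathcal U+\mathcal A_\alpha\mathcal U)\big)
=\mathcal U^t\mathcal F_\alpha\mathcal U .
\]
Let $U$ be the value of $\mathcal U$ at $s=l$. Integrating in $s$ gives
\eqref{B}. The construction does not require $u_{\le s}$ to stay near the sphere
for $s<l$, so the degree of $u$ is no obstruction.

We have
\begin{equation}\label{ds}
|\pr_su_{\le s}|\les\sum_{|j-s|\le2}2^{-j}\phi_j^*,\qquad
|\nabla u_{\le s}|\les\sum_{j\le s+2}\phi_j^* .
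\end{equation}
Consequently
\begin{equation}\label{Ba}
|B_a|\les|\nabla u_{\le-l}|+\sum_{j,j'\le l+2,\ j'\le j+4}2^{-j}\phi_j^*\phi_{j'}^* .
\end{equation}
By Bernstein's inequality and Proposition \ref{waves}, a term of this sum has
$\LL63$ norm $O(2^{j'-j}\tilde m_{j'}\|\phi_j\|_{\LL63})$. Young's inequality and
\eqref{lowx} give $\|B_a\|_{\LL63}\les M$. Since $\pr_aU=UB_a-A_aU$, the last
assertion follows from \eqref{dw}.
\end{proof}

We now change gauge. Let $\psi=U^t\chi$ and $\psi_a=U^t\chi_a$. Then
$|\psi|+2^{-l}|\psi_a|\les\phi_l^*$, and \eqref{system} becomes
\begin{equation}\label{eqpsi}
(\pr_t-i\Delta)\psi=U^tF-i\pr_a(U^tF_a)+i\pr_a(B_a\psi)+iB_a\psi_a-B_0\psi .
\end{equation}
Put $\Psi_l=\tP_l\psi$. We can recover $\phi_l$ from $\Psi_l$ up to a quadratic
remainder:
\begin{equation}\label{recover}
\phi_l=\re(U\Psi_l)+R_l,\qquad
\|R_l\|_{\LL3{3/2}}+\|R_l\|_{\LL22}\les2^{-l}Mb_l .
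\end{equation}
Indeed, $R_l=(w\cdot\phi_l)w+\re\big(U(\psi-\Psi_l)\big)$, and the first term is
bounded by \eqref{n1}. For the second write $\psi=V\phi_l$ with
$V=U^t(\Pi-iw\times)$. If $\tilde K$ is the kernel of $\tP_l$, then
\[
(\psi-\Psi_l)(x)=\int\tilde K(h)\big(V(x)-V(x-h)\big)\phi_l(x-h)\,dh .
\]
The bound follows from $\|\nabla V\|_{\LL63}\les M$ and $\|\phi_l\|_S\les b_l$.

We estimate $\Psi_l$ by duality. For a $\mathbb{C}^3$-valued
$G\in L^\infty_t(L^1_x\cap L^\infty_x)$ define
\[
W_e(t)=-\int_t^{t_1}e^{i(t-s)\Delta}Q_eG(s)\,ds
\]
and
\[
[G]_l^2=\sum_e\Big(\|W_e\|_{\LL\infty2}^2+\|W_e\|_{\LL36}^2
+\big\||W_e||Q_eG|\big\|_{L^1_{t,x}}\Big).
\]

\begin{proposition}\label{dual}
We have $\big|\iint\Psi_l\cdot\bar G\,dx\,dt\big|\les c_l\,[G]_l$.
\end{proposition}

\begin{proof}
Fix $e$, write $W=W_e$, and normalize $[G]_l=1$. Since
$(\pr_t-i\Delta)W=Q_eG$, the function $W$ is a fast wave of size $O(1)$, with
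$\sigma=|W|^2$ and $g=2\re(\bar W\cdot Q_eG)$. Integration by parts gives
\[
\iint Q_e\psi\cdot\bar G=-\int\psi(t_0)\cdot\bar W(t_0)
-\iint(\pr_t-i\Delta)\psi\cdot\bar W .
\]
The first term is $O(c_l)$. In the second we insert \eqref{eqpsi} and move the
outer derivatives to $W$. The terms with $F$ and $F_a$ are $O(M^2b_l)$, by
Proposition \ref{cov}. It remains to bound
\[
\iint\big(2^l|B_1|+2^l|B_2|+|B_0|\big)\phi_l^*\,W^* .
\]

By Bernstein's inequality and \eqref{sm}, $|\pr_\alpha u_{\le-l}|\les2^{-l}$. As
$|I|\le1$, the first term of \eqref{B} contributes at most a constant times
$\|\phi_l\|_{\LL\infty2}\|W\|_{\LL\infty2}\les c_l$.

By \eqref{bil2} and \eqref{bil3}, the sum in \eqref{Ba} contributes at most
\[
\sum_{j'\le j+4}2^{l-j}\|\phi_j^*\phi_l^*\|_{L^2_{t,x}}\|\phi_{j'}^*W^*\|_{L^2_{t,x}}
\les c_l\sum_{j'\le j+4}2^{(j'-j)/2}\tilde m_j\tilde m_{j'}\les c_l .
\]
Finally, by \eqref{ds}, \eqref{lowt} and \eqref{bil2}, the integral in the bound
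for $B_0$ contributes at most
\[
\int_{-l}^l\sum_{|j-s|\le2}2^{-j}\|\phi_j^*W^*\|_{L^2_{t,x}}
\|\pr_tu_{\le s}\|_{\LL63}\|\phi_l\|_{\LL36}\,ds
\les Mb_l\sum_{j\le l+2}2^{(j-l)/2},
\]
which is $O(c_l)$.
\end{proof}

\begin{proof}[Proof of the Main Proposition]
Theorem \ref{strich} a) gives $[G]_l\les\|G\|_{\LL{3/2}{6/5}}$. Hence
$\|\Psi_l\|_{\LL36}\les c_l$. Apply $\tP_l$ to \eqref{recover} and use Bernstein's
inequality:
\[
\|\phi_l\|_{\LL36}\les\|\Psi_l\|_{\LL36}+2^l\|R_l\|_{\LL3{3/2}}\les c_l .
\]
Proposition \ref{waves} gives $\|\phi_l\|_{\LL\infty2}\les c_l$, and interpolation
gives the $\LL63$ bound. This is \eqref{goal}.
\end{proof}

\section{The endpoint estimate and local uniqueness}

The $\LL2\infty$ Strichartz estimate fails in two dimensions \cite{MS}. We show
that for the frequencies up to $2^k$ the loss is at most $k^{1/2}$. The proof of
uniqueness needs exactly this power.

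\begin{proposition}\label{endpoint}
If $u$ is a weak solution on $[0,1]$ satisfying \eqref{H} with $\eps$ small, then
for all $k\ge1$
\[
\int_0^1\|\nabla u_{\le k}(t)\|_{L^\infty}^2\,dt\les\eps^2k .
\]
\end{proposition}

\begin{proof}
We use the previous sections with $n=k$ and $I=[0,1]$. By \eqref{allM} and
\eqref{env}, $\sum_{l=1}^kc_l^2\les\eps^2$. By \eqref{H} and \eqref{recover},
\[
|\nabla u_{\le k}|\les\eps+\sum_{l=1}^k\omega_l*|R_l|+\sum_{l=1}^k\omega_l*|\Psi_l| .
\]
Since $\|\omega_l*|R_l|\|_{\LL2\infty}\les2^l\|R_l\|_{\LL22}\les c_l$, the first
sum has norm $O(\eps k^{1/2})$.

We test the second sum against a bounded, compactly supported $g\ge0$ with
$\|g\|_{\LL21}\le1$. The result has the form
$\sum_l\iint\Psi_l\cdot\bar G_l$, where $|G_l|\le\omega_l*g$. By Proposition
\ref{dual} it suffices to prove
\begin{equation}\label{sumG}
\sum_{l=1}^k[G_l]_l^2\les k .
\end{equation}

For $C>1$ let
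\[
\KK_l(t,x)=\frac{4^l}{1+4^l|t|}\,\mathbf 1_{\{C^{-1}2^l|t|\le|x|\le C2^l|t|\}}
+\frac{4^l}{(1+4^l|t|)^2}.
\]
For a suitable $C$, the kernels of $e^{it\Delta}Q_e$ and $e^{it\Delta}Q_e^2$ are
$O(\KK_l)$. Inside the annulus this is the dispersive estimate, and outside it the
phase is nonstationary. Convolution with $\omega_l$ preserves such a bound, with
$C$ replaced by $2C$. Indeed, a point outside the larger annulus is at distance
$\gtrsim2^l|t|$ from the smaller one, and the mass of $\omega_l$ beyond that
distance is $O((1+4^l|t|)^{-1})$. We fix $C$ large enough to allow three such
convolutions, and set
\[
\Gamma_l=\iint\KK_l(t-s,x-x')\,g(t,x)\,g(s,x')\,dx\,dt\,dx'\,ds .
\]

The kernel bounds give $\||W_e||Q_eG_l|\|_{L^1_{t,x}}\les\Gamma_l$. For disjoint
intervals $I_r$ they also give
\[
\sum_r\Big\|\int_{I_r}e^{-is\Delta}Q_eG_l(s)\,ds\Big\|_{L^2}^2
=\sum_r\int_{I_r}\!\int_{I_r}\big\langle e^{i(t-s)\Delta}Q_e^2G_l(s),G_l(t)\big\rangle
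\,ds\,dt\les\Gamma_l .
\]
By Theorem \ref{strich} b), therefore, $[G_l]_l^2\les\Gamma_l$.

A point $(t,x)$ with $t\ne0$ lies in only $O(1)$ of the annuli. Hence
\[
\sum_{l=1}^k\KK_l(t,x)\les\min(4^k,|t|^{-1}).
\]
The integral of the right side over $[-1,1]$ is $O(k)$. Young's inequality in time
now gives $\sum_l\Gamma_l\les k$, which proves \eqref{sumG}.
\end{proof}

\begin{proposition}\label{uniq}
If $\eps$ is small depending on $\Lambda$, two weak solutions $u,\tu$ on $[0,1]$
which satisfy \eqref{H} and have the same initial value are equal.
\end{proposition}

\begin{proof}
Let $X=u-\tu$. We have $X(0)=0$, $\pr_tX\in L^\infty_tH^{-1}_x$ and
$\nabla X\in\LL\infty2$. Hence $\|X\|_{L^\infty_tH^1_x}\les1$, and we may use $X$
as a test function:
\[
\frac12\frac{d}{dt}\|X\|_{L^2}^2
=-\int(u\times\pr_au-\tu\times\pr_a\tu)\cdot\pr_aX
=\int X\cdot(\pr_au\times\pr_a\tu).
\]
The component of $\pr_a\tu$ along $u$ is $u\cdot\pr_a\tu=X\cdot\pr_a\tu$. The cross
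product of $\pr_au$ with the remaining part of $\pr_a\tu$ is parallel to $u$, and
$X\cdot u=\frac12|X|^2$. Therefore
\begin{equation}\label{diff}
\frac{d}{dt}\|X\|_{L^2}^2\les\int|X|^2\big(|\nabla u|^2+|\nabla\tu|^2\big).
\end{equation}

Let $l$ be large and $j=\lfloor l/3\rfloor$. Since $\|X_{\le j}\|_{L^2}\les1$ and
$\|\pr_tX_{\le j}\|_{L^2}\les2^j$, the function $X_{\le j}$ is a slow wave of size
$O(2^{j/2})$, with $p=0$. By Proposition \ref{waves} with $n=k=l$, the functions
$Q_e\phi_l$ are fast waves of size $O(1)$ on $[0,1]$. Also
$\|X_{>j}\|_{\LL\infty4}\les2^{-j/2}$ by Bernstein's inequality, and
$\|\phi_l\|_{L^4_{t,x}}\les1$ by \eqref{allM}. Lemma \ref{bil} and H\"older's
inequality give
\[
\big\||X||\nabla u_l|\big\|_{L^2_{t,x}}\les2^{j-l/2}+2^{-j/2}\les2^{-l/6}.
\]
Thus $\||X||\nabla u_{>k}|\|_{L^2_{t,x}}^2\les2^{-k/3}$ for large $k$, and the
same holds for $\tu$.

Split both gradients in \eqref{diff} at frequency $2^k$. Gronwall's inequality and
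Proposition \ref{endpoint} give
\[
\sup_{0\le t\le1}\|X(t)\|_{L^2}^2\les2^{-k/3}e^{C\eps^2k},
\]
with $C$ depending only on $\Lambda$. For small $\eps$ the right side tends to
zero as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $\Lambda^2=2E_0+4$, let $\eps$ be as in Proposition \ref{uniq}, and let
$\eta\le1$ be a small multiple of $\eps^2$. By \eqref{jump}, for small $t$ we have
$\|\nabla u(t)\|_{L^2}\le\Lambda$ and
$\|\nabla u(t)-\nabla u(0)\|_{L^2}^2\le3\eta$, and likewise for $\tu$.

Rescale both solutions with $\lambda=2^{-m}$. This replaces
$\|\phi_j(0)\|_{L^2}$ by $\|\phi_{j+m}(0)\|_{L^2}$. As $m\to\infty$,
\[
\sum_{j\ge1}\|\phi_{j+m}(0)\|_{L^2}^2\to0,\qquad
\sup_{j\le0}2^{j/6}\|\phi_{j+m}(0)\|_{L^2}\to0 .
\]
For large $m$ both rescaled solutions therefore satisfy \eqref{H} on $[0,1]$, and
Proposition \ref{uniq} applies.
\end{proof}

\section{Proof of the Main Theorem}

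We need weak solutions which satisfy the energy inequality. Their existence goes
back to \cite{SSB}; we include a short proof.

\begin{lemma}\label{exist}
For every $u_0\in\EE$ there is a weak solution on $[0,\infty)$ with $u(0)=u_0$ and
$E(u(t))\le E(u_0)$ for all $t$.
\end{lemma}

\begin{proof}
Let $v^n=(1-n^{-2}\Delta)^{-1}u^n$ and solve $\pr_tu^n=u^n\times\Delta v^n$ with
$u^n(0)=u_0$. This is an ordinary differential equation in
$u_0+(L^2\cap L^\infty)$. It preserves $|u^n|=1$, so its solution is global and
$|v^n|\le1$. The quantity
\[
\tfrac12\|\nabla v^n\|_{L^2}^2+\tfrac12n^{-2}\|\Delta v^n\|_{L^2}^2
\]
has derivative $-\int\Delta v^n\cdot\pr_tu^n=0$, and initially it is at most
$E(u_0)$. Since $u^n-v^n=-n^{-2}\Delta v^n$, we get $\|u^n-v^n\|_{L^2}=O(1/n)$ and
$\pr_tu^n=\pr_a(v^n\times\pr_av^n)$. In particular $\pr_tv^n$ is bounded in
$L^\infty_tH^{-1}_x$. By the theorems of Rellich and Arzel\`a-Ascoli, a
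subsequence of $v^n$ converges in $L^2_{loc}$, locally uniformly in time. The
gradients converge weakly, and the limit has the required properties.
\end{proof}

Fix $E_0$ and let $\eta$ be given by Theorem \ref{local}. By time reversal, that
theorem and Lemma \ref{exist} also hold backwards in time.

\begin{lemma}\label{cons}
Let $u$ be a weak solution on $[0,T]$ with $E(u(0))\le E_0$. If
\[
E(u(0))-\eta\le E(u(t))\le E(u(0))\qquad\text{for all }t\in[0,T],
\]
then its energy is constant.
\end{lemma}

\begin{proof}
Fix $t_*\in(0,T]$. Let $\tu$ be a weak solution on $[0,t_*]$ with
$\tu(t_*)=u(t_*)$ and energy at most $E(u(t_*))$. Let $s$ be the least time such
that $u=\tu$ on $[s,t_*]$. Both solutions have energy at most
$E(u(0))\le E(u(s))+\eta$ at all times. If $s>0$, Theorem \ref{local}, applied
backwards from $s$, contradicts the choice of $s$. Hence $s=0$, and
$E(u(0))=E(\tu(0))\le E(u(t_*))$.
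\end{proof}

\begin{proof}[Proof of the Main Theorem]
\emph{Existence and ii).} Take a solution $u$ from Lemma \ref{exist} and let
\[
T_1=\inf\{t\ge0:\ E(u(t))<E(u_0)-\eta\},
\]
with $T_1=\infty$ if the set is empty. Lower semicontinuity of the energy shows
that $T_1>0$, and that $E(u(T_1))\le E(u_0)-\eta$ if $T_1$ is finite. By Lemma
\ref{cons} the energy is constant on $[0,T_1)$. Together with weak continuity,
this shows that $u$ is continuous into $\EE$ there.

If $T_1$ is finite, discard the solution after $T_1$ and repeat the construction
from $u(T_1)$. The process stops after at most $E_0/\eta$ restarts. The pieces
join continuously in $L^2_{loc}$, so they form a weak solution with nonincreasing
energy.

On a compact subinterval of $[T_r,T_{r+1})$ the gradients $\nabla u(t)$ form a
compact subset of $L^2$. After one rescaling, \eqref{H} holds at all these times.
The bound \eqref{allM}, on finitely many unit intervals, and the Littlewood-Paley
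inequality give $\nabla u\in L^4_{t,x}$.

\emph{Uniqueness and iii).} Suppose that $\tu\ne u$, and let $s<T$ be the largest
time such that they agree on $[0,s]$. The solution $u$ satisfies
\eqref{small-jump} at $s$, and $E(u(s))\le E_0$. By Theorem \ref{local}, $\tu$
must violate \eqref{small-jump} at $s$. This proves the first assertion of iii),
and with it the uniqueness in i). If $E(\tu(t))\le E(u_0)$ for all $t$ and
$s<T_1$, then $E(\tu(s))=E(u_0)$ and \eqref{small-jump} does hold at $s$. So in
this case $s\ge T_1$, which is the second assertion.

\emph{Continuous dependence.} Let $u^n$ be the solution with data $u_0^n$. As in
Lemma \ref{exist}, every subsequence has a further subsequence which converges in
$L^2_{loc}$, locally uniformly in time, to a weak solution with data $u_0$ and
energy at most $E(u_0)$. By iii) the limit equals $u$ on $[0,T_1)$. Thus, if
$t_n\to t<T_1$, then $\nabla u^n(t_n)$ converges weakly to $\nabla u(t)$. Since
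\[
\limsup_nE(u^n(t_n))\le E(u_0)=E(u(t)),
\]
the convergence is strong. This proves iv).
\end{proof}

\end{document}
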